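\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{\large\bf Untangling thick spheres in $\R^3$ with a linear bound\\
on global curvature energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every embedded $2$-sphere in $\R^3$ of thickness at least one and
area $A$ can be deformed into a round sphere through embedded spheres of
thickness at least one and area at most $CA$, where $C$ is an absolute constant.
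The diameter also grows by at most a constant factor, and the deformation takes
polynomial time. Thus the three-dimensional Schoenflies theorem holds with a
bound of the best possible order. For hyperspheres of dimension at least five,
Nabutovsky has shown that there is no computable bound at all. For the $L^p$
norms of global curvature with $2<p<\infty$ we deduce a polynomial bound on all
energy barriers in the space of embedded spheres.

The proof has two parts. A quantitative light bulb trick shows that the tubes
which join several disjoint spheres into one can be rearranged freely at linear
cost. This reduces the problem to removing a union of spheres by surgery, which
is done with the help of a grid of mesh $A^{1/3}$.
\end{abstract}

\section{Introduction}

How much curvature energy does it take to untangle an embedded sphere? By
Alexander's theorem \cite{Al}, every smoothly embedded $2$-sphere in $\R^3$ is
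isotopic to a round one. Kolasi\'nski, Strzelecki and von der Mosel \cite{KSM}
characterized embedded $W^{2,p}$ surfaces, $p>2$, by the $p$-integrability of
their global tangent-point curvature. They also showed that, for given area,
only round spheres minimize its $L^p$ norm. Energies of this kind are meant to
lead a surface to a good representative of its isotopy class, and they are used
in this way in computations \cite{YBSC}. One therefore wants to know how high
the energy must climb on the way from a given sphere to the minimizer.
Compactness theorems such as those of \cite{KSM2} give no estimate for this
barrier.

We show that for $p=\infty$ the barrier is at most a constant multiple of the
initial energy. For finite $p$ we obtain a polynomial bound.

\subsection{Statement of results}

We write $|\Sigma|$ for the area of a surface $\Sigma$.

\begin{definition}[\textbf{Global curvature and thickness}]
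Let $\Sigma\subset\R^3$ be a closed embedded $C^1$ surface. Its \emph{global
tangent-point curvature} and its scale invariant energies are
\[
\K(x):=\sup_{y\in\Sigma\setminus\{x\}}\frac{2\dist(y,x+T_x\Sigma)}{|y-x|^2},
\qquad
\E_p(\Sigma):=|\Sigma|^{1-2/p}\,\|\K\|_{L^p(\Sigma)}^2,\quad 2<p\le\infty .
\]
The \emph{thickness} of $\Sigma$ is $1/\sup\K$. We call $\Sigma$ \emph{thick}
if its thickness is at least $1$.
\end{definition}

Thickness coincides with Federer's reach \cite[Theorem 4.18]{Fe}, and thick
surfaces are of class $C^{1,1}$. The energy $\E_\infty$ is area divided by
squared thickness, the analogue of ropelength for surfaces.

\begin{theorem}[\textbf{Linear Schoenflies theorem}]\label{main}
There is an absolute constant $C$ with the following property. For every thick
sphere $\Sigma\subset\R^3$ there is an isotopy $(\Sigma_t)_{0\le t\le T}$
through thick spheres, from $\Sigma$ to a round sphere of radius $1$, such that
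\begin{enumerate}
\item[\rm(1)] $|\Sigma_t|\le C\,|\Sigma|$ for all $t$;
\item[\rm(2)] $\diam\Sigma_t\le C\diam\Sigma$ for all $t$;
\item[\rm(3)] the isotopy has speed at most $1$, and $T\le C\,|\Sigma|^{10}$.
\end{enumerate}
\end{theorem}

After scaling, (1) says that any sphere of positive thickness can be made round
with $\E_\infty(\Sigma_t)\le C\E_\infty(\Sigma)$. By (2), a sphere of thickness
$\tau$ in the unit ball can be made round inside that ball while its thickness
stays above a fixed multiple of $\tau$. Both bounds are evidently optimal up to
the constant. We have not tried to optimize the exponent in (3).

\begin{theorem}[\textbf{Barriers for finite $p$}]\label{finitep}
Let $2<p<\infty$. Every embedded $W^{2,p}$ sphere $\Sigma\subset\R^3$ is joined
to a round sphere by a $C^1$ isotopy through embedded $W^{2,p}$ spheres with
\[
\E_p(\Sigma_t)\le C(p)\,\E_p(\Sigma)^{p/(p-2)} .
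\]
\end{theorem}

\begin{remark*}
The complexity of isotopies between thick embeddings is one of the basic
questions of quantitative topology; see the introduction of \cite{KKM}. Apart
from curves, the known answers are negative. Nabutovsky \cite{Na} proved that
for $m$-spheres in $\R^{m+1}$, $m\ge5$, statement (1) fails with any computable
function of the initial volume on the right-hand side. Nabutovsky and Weinberger
\cite{NW} found the same phenomenon for unknotted $m$-spheres in $\R^{m+2}$,
$m\ge3$. For unknotted $2$-spheres in $\R^4$, Lishak and Nabutovsky \cite{LN}
showed that the barrier outgrows every tower of exponentials of fixed height.
For unknotted curves in $\R^3$ a polynomial bound follows from Dynnikov's work
\cite{Dy}, see \cite[Section 1]{LN}. For spheres in $\R^3$ we are not aware of
an earlier polynomial bound.
\end{remark*}

\begin{remark*}
The closest positive result is the interpolation theorem of Ketover, Liokumovich
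and Song \cite{KLS}; see also \cite[Proposition 4.6]{CGK}. It simplifies a
sphere lying near a strictly stable minimal sphere with an arbitrarily small
increase of area. The idea of treating a sphere as sheets joined by necks, and
of undoing knotted necks by the light bulb trick, is found there. Those necks
may be arbitrarily thin and the sheets arbitrarily close, so thickness is not
controlled. In our setting every neck needs room and pays for its length.
\end{remark*}

\begin{remark*}
We do not decide whether one can take $C=1$ in (1). This is the analogue for
surfaces of the Gordian unknot problem, cf.\ \cite{CH}. Nor do we know whether
the exponent in Theorem~\ref{finitep} can be lowered to $1$, or whether
Theorem~\ref{main} extends to families of spheres, which would give a
quantitative form of Hatcher's theorem \cite{Ha}.
\end{remark*}

\subsection{Main ideas and plan of the proof}

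Alexander's argument cuts a sphere along innermost circles of plane sections and
then reassembles the pieces by pushing discs across balls. These balls may
contain other parts of the sphere, which get compressed. A constant loss of
thickness at each of many steps leaves no useful bound, so we avoid the
reassembly altogether.

We work with \emph{systems} of disjoint spheres in the cubic lattice. In a
system we are allowed to cut necks and to delete tiny components. A system is
turned into a single sphere by joining its components with a tree of thin tubes.
Section~\ref{sec:tubes} shows that the choice of tubes is immaterial: any two
choices are connected by an isotopy of linear cost. The key is that loops in the
region between two lattice spheres can be contracted through loops of linear
length and bounded multiplicity. The light bulb trick then converts such
homotopies into isotopies. The tubes can thus be drawn afresh after each move,
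and no loss accumulates.

In Section~\ref{sec:remove} we remove a lattice sphere of area $N$ by moves of
linear cost. A system inside a cube of side $R$ can be removed by a plane sweep
at cost $R^3$, which we can afford for $R\approx N^{1/3}$. A general sphere is
much more spread out. We normalize it with respect to a grid of mesh $N^{1/3}$,
in the spirit of Kneser \cite{Kn} and of Federer and Fleming \cite{FF}. A well
chosen grid has only $O(N^{1/3})$ intersections of its edges with the sphere.
The normalized system then lies in $O(N^{1/3})$ coordinate planes, and so it can
be shrunk into a single cube of side $O(N^{1/3})$.

Section~\ref{sec:prelim} contains the passage between thick surfaces and lattice
surfaces. Both theorems are deduced in Section~\ref{sec:end}.

\section{Preliminaries}\label{sec:prelim}

The letter $C$, the symbol $O(\cdot)$ and the word \emph{bounded} refer to
absolute constants. Neighbourhoods of lattice objects are taken in the maximum
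norm. We use two classical facts.

\emph{Shelling} \cite{Bi}. Let a closed disc be divided into finitely many
polygonal discs, called cells, and let one cell be prescribed. Then the other
cells can be removed one at a time so that each removed cell meets the boundary
of the current disc in an arc, and what remains is a disc.

\emph{Smoothing} \cite{Mo,Mu,Ce}. If a homeomorphism supported in the interior
of a cube in $\R^3$ carries one smooth surface to another, then so does a smooth
ambient isotopy supported in that cube.

\subsection{Lattice surfaces and their roundings}

Let $1/\eta$ be a positive integer. An \emph{$\eta$-surface} is a closed
embedded surface which is a finite union of squares of the lattice $\eta\Z^3$.
For $\eta=1$ we speak of a \emph{lattice surface}. We colour a cube black if it
lies inside an odd number of components, and white otherwise. The boundary of a
finite set of black cubes is a surface if and only if, among the eight cubes at
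each vertex, those of either colour are connected through faces. In particular,
the four cubes around an edge never form a checkerboard.

All polyhedral surfaces below will be $\eps$-surfaces for one absolute constant
$\eps$, which is fixed in the proof of Lemma~\ref{onetube}. Let $\phi\ge0$ be
smooth and even, of integral $1$, and positive exactly on $(-\eps/4,\eps/4)$.
For an $\eps$-surface $S$ with black region $Y$, define its \emph{rounding} by
\[
\widetilde S:=\{g_S=0\},\qquad
g_S:=\mathbf 1_Y*(\phi\otimes\phi\otimes\phi)-\tfrac12 .
\]
Consider the cube of side $\eps$ centred at a lattice point, taken as the
origin, and put $s_i=\int_{-\infty}^{x_i}\phi$. There $g_S+\frac12$ is the
trilinear interpolation of the eight colours. Up to symmetries and exchange of
colours, it is constant or one of
\begin{gather*}
s_1,\qquad s_1s_2,\qquad s_1s_2s_3,\qquad s_1(1-s_2s_3),\qquad s_1s_2+(1-s_2)s_3,\\
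s_1s_2+s_2s_3+s_3s_1-2s_1s_2s_3 .
\end{gather*}
In each case $\frac12$ is a regular value on every open face of $[0,1]^3$, of
any dimension, and the level set is a disc. Hence $\widetilde S$ is the image of
$S$ under a locally determined homeomorphism preserving these small cubes, and
\begin{equation}\label{regular}
|g_S|+|\nabla g_S|\ge 1/C,\qquad |\nabla^2g_S|\le C .
\end{equation}
By Taylor's formula, a surface $\{h=0\}$ satisfies
\begin{equation}\label{level}
\K\le\max(2,\Lambda/c)
\end{equation}
if $|\nabla h|\ge c$ on it and $|\nabla^2h|\le\Lambda$ within distance $1$ of
it. So roundings have thickness at least $1/C$.

Two $\eps$-surfaces differ by a \emph{local isotopy} if an ambient isotopy
supported in a cube of bounded side carries one to the other. Their roundings
are then smoothly isotopic within a slightly larger cube. Up to lattice
translations there are only finitely many possibilities for the two surfaces
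near that cube, and we fix one smooth isotopy for each. Consequently, \emph{a
local isotopy is realized on the roundings with thickness at least $1/C$, with a
bounded change of area, and in bounded time at unit speed.}

\begin{lemma}\label{approx}
Let $\Sigma$ be a sphere of thickness at least $10^4$. There is a lattice sphere
$S$ with $|S|\le C|\Sigma|$ such that $\Sigma$ is isotopic to $\widetilde S$, in
bounded time at unit speed, through spheres of thickness at least $1/C$ and area
at most $C|\Sigma|$.
\end{lemma}

\begin{proof}
Let $u$ be the signed distance from $\Sigma$, positive inside. Let $Y$ be the
union of the cubes $v+[-3,3]^3$ with $v\in4\Z^3$ and $u(v)>0$. At every lattice
point the colouring of the eight adjacent unit cubes is monotone in each
coordinate, so $S:=\partial Y$ is a lattice surface. Put $h_t=(1-t)u+tg_S$.
Where $|u|\ge10$, the functions $u$ and $g_S$ have the same sign, so $h_t\ne0$.

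For $x\in\Sigma$ choose a signed coordinate vector $e$ with
$\partial_eu(x)\ge1/\sqrt3$. Then $\partial_eu\ge\frac12$ on $B(x,100)$. It
follows that $\mathbf 1_Y$, and with it $g_S$, is nondecreasing in the direction
$e$ near $B(x,20)$. Thus $|\nabla h_t|\ge(1-t)/2$ on $\{h_t=0\}$. For $t$ close
to $1$, \eqref{regular} gives a lower bound as well, so $|\nabla h_t|\ge1/C$ on
$\{h_t=0\}$ for all $t\in[0,1]$. These level sets therefore form an isotopy of
bounded speed, and \eqref{level} bounds their thickness from below. Their areas,
and that of $S$, are at most $C$ times the volume of $\{|u|\le12\}$, which is at
most $C|\Sigma|$.
\end{proof}

\subsection{Systems of spheres and their moves}

A \emph{system} is a lattice surface, possibly empty, whose components are all
spheres. To \emph{flip} a union of cubes is to exchange the colours in it. A
\emph{block} is a unit cube, an L-shaped union of three unit cubes, or a
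$2\times2\times2$ cube with one unit cube removed. A \emph{layer} is a slab
$k\le x_i\le k+1$ with $k\in\Z$.

\begin{definition}[\textbf{Moves}]
Two systems are related by a \emph{move} if one of them, $S$, is turned into the
other by one of the following operations:
\begin{enumerate}
\item[(i)] a \emph{push}: flip a block $q$ such that $q\cap S$ is a disc in
$\partial q$;
\item[(ii)] a \emph{cut}: flip a unit cube $q$ such that $q\cap S$ is a ring of
four faces;
\item[(iii)] a \emph{deletion}: flip a unit cube $q$ with $\partial q\subset S$;
\item[(iv)] a \emph{duplication}: replace a layer by two identically coloured
layers, shifting one of the adjacent half-spaces by one unit.
\end{enumerate}
\end{definition}

Each of these four operations automatically turns a system into a system.

\begin{definition}[\textbf{Size}]
A \emph{hull} of $S$ is a set of unit cubes, connected through faces, which
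contains both cubes adjacent to each square of $S$. The \emph{size} of $S$ is
the least number of cubes in a hull.
\end{definition}

Area is at most three times size. If $S$ lies in a connected union of $n$
lattice squares and cubes, then its size is $O(n)$. Projecting a hull onto a box
shows that a smallest hull can be found within distance $1$ of the bounding box
of $S$. Similarly, undoing a duplication does not increase size.

\section{From moves to isotopies}\label{sec:tubes}

The goal of this section is the following result.

\begin{proposition}\label{lift}
Let $S_0,\dots,S_k$ be nonempty systems of size at most $n$ and diameter at most
$d$, each related to the next by a move. Suppose that $S_0$ and $S_k$ are
connected. Then $\widetilde S_0$ is isotopic to $\widetilde S_k$, in time
$O(kn^6)$ at unit speed, through spheres of thickness at least $1/C$, area
$O(n)$ and diameter $O(d)$.
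\end{proposition}

\subsection{Contracting loops between two spheres}

Let $A$ and $B$ be disjoint lattice spheres with $|A|+|B|\le n$, contained in
the interior of a lattice box $Q$ with sides at most $n$. Let $V$ be the closure
of the component of $Q\setminus(A\cup B)$ which is adjacent to both spheres. It
is a $3$-manifold in $\R^3$ bounded by spheres, so $H_1(V)=0$.

A \emph{walk} is a path along lattice edges of $V$. It has \emph{weight} at most
$K$ if it has at most $Kn$ steps and uses no edge more than $K$ times. An
\emph{elementary homotopy} inserts or deletes either an edge traversed there and
back, or the boundary of a lattice square in $V$. A sequence of elementary
homotopies is \emph{light} if all walks in it have bounded weight.

\begin{lemma}\label{walks}
Any two walks of bounded weight with the same endpoints are connected by a light
homotopy with $O(n^4)$ steps.
\end{lemma}

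\begin{proof}
\emph{Step 1. Simple loops on $A$ or $B$.} Such a loop bounds a disc of at most
$n$ squares. Collapse the disc to the base point of the loop. The boundary walks
of the intermediate complexes use each edge at most twice. This gives a light
contraction with $O(n)$ steps.

\smallskip
\emph{Step 2. Loops in a slice.} A \emph{slice} is a connected component of the
union of the cubes of $V$ in one horizontal layer. It has the form
$F\times[k,k+1]$, where $F$ is a disc with holes. The boundary of each hole lies
on $A$ or $B$, and the holes have total perimeter at most $n$.

Consider first a simple loop of length $O(n)$ in $F\times\{k\}$. It bounds a
planar disc $\Delta$, which we regard as a cell complex whose $2$-cells are
squares of $F$ and entire holes. We collapse $\Delta$ to the base point and
follow the boundary walk. At each stage the complex is a tree-like union of
discs and edges. Unless it is a point, one of these pieces contains just one
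vertex $v$ which is a cut vertex or the base point. If this piece is an edge,
remove it. If it is a disc, let $w\ne v$ be its lexicographically first or last
vertex. Then $w$ has degree two and lies in a single $2$-cell.
\begin{itemize}
\item If this cell is a square of $F$, remove it together with $w$ and the two
edges at $w$. The length of the boundary walk does not change.
\item If it is a hole, remove it together with one edge at $w$. The boundary
walk grows by at most the perimeter of the hole, and Step~1 realizes this change
by a light homotopy in $V$.
\end{itemize}
Each hole is removed once, so all boundary walks have length $O(n)$. They use
each edge at most twice. We obtain a light contraction with $O(n^2)$ steps.

An arbitrary loop of bounded weight in the slice is first pushed into
$F\times\{k\}$, edge by edge. Then its simple subloops are contracted one after
another. This is a light contraction with $O(n^3)$ steps.

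\smallskip
\emph{Step 3. Short paths.} Let $X$ be a finite connected subcomplex of the
plane lattice. Call an edge of $X$ a frontier edge if it lies in fewer than two
squares of $X$, and let $m$ be the number of such edges. Then any two vertices
of $X$ are joined in $X$ by a simple path of length at most $2m$. Indeed, the
width and height of $X$ add up to at most $m$. Take a monotone lattice path
between the two vertices. Each part of it outside $X$ can be bypassed along
frontier edges, because the frontier of each complementary component is
connected. The monotone path and the frontier together have at most $2m$ edges.

This applies to the base $F$ of a slice, where $m$ is the perimeter. It also
applies to a connected intersection $F\cap F'$, where $m=O(n)$.

\smallskip
\emph{Step 4. The tree of slices.} Form a graph with one vertex for each slice
and one edge for each component of the intersection of two slices. The
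Mayer--Vietoris sequence for the even and the odd layers, together with
$H_1(V)=0$, shows that this graph is a tree. In particular, nonempty
intersections of slices are connected.

Choose a root slice and a vertex $o$ in it. For every other slice $W$ choose a
vertex $o_W$ which it shares with its parent, and put $o_W=o$ for the root. If
$\partial Q\subset V$, we restrict these choices. The slices meeting
$\partial Q$ form a path in the tree. We take the lowest as the root, and choose
the vertices $o_W$ of all these slices on one vertical edge of $Q$.

Let $P_W$ be the walk from $o$ to $o_W$ which visits the chosen vertices of the
ancestors of $W$ in order, following a shortest path in each ancestor. An edge
lies in at most two slices, so $P_W$ uses it at most twice. Each slice meeting
$\partial Q$ contributes at most one step, except the last, which contributes
$O(n)$. The other slices have total perimeter at most $n$. By Step~3, $P_W$ has
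bounded weight.

A \emph{standard walk} to a vertex $x$ consists of $P_W$, for a slice $W\ni x$,
followed by a shortest path in $W$ from $o_W$ to $x$. Any two standard walks to
$x$ are lightly homotopic. If they use the same slice, this is Step~2. Otherwise
they use a slice $W$ and a child $W'$ of it. Join $o_{W'}$ to $x$ by a simple
path $\sigma$ of length $O(n)$ in $W\cap W'$. By Step~2, applied in $W$ and in
$W'$, both walks are lightly homotopic to $P_{W'}\sigma$.

Fix a standard walk $P(x)$ for each $x$. Every edge $e$ from $x$ to $y$ lies in
a slice, so Step~2 now shows that $P(x)e$ is lightly homotopic to $P(y)$. Let
$e_1\cdots e_l$ be a walk of bounded weight through the vertices
$x_0,\dots,x_l$. It is lightly homotopic, in turn, to each of the walks
\[
P(x_0)^{-1}\,P(x_i)\,e_{i+1}\cdots e_l,\qquad i=0,\dots,l,
\]
with a bound on the weight that does not depend on $i$. The last of these walks
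depends only on the endpoints. The total number of steps is $O(n^4)$.
\end{proof}

\subsection{Moving one tube}

We keep the notation $A,B,Q,V$. An \emph{arc} is a simple lattice path in some
$\eta\Z^3$ which runs from $A$ to $B$ through the interior of $V$. For an arc
$\tau$, let $A\#_\tau B$ be the sphere obtained by flipping the
$\eps_0$-neighbourhood of $\tau$ in $V$. The absolute constant $\eps_0$ is
chosen below, small compared with all meshes $\eta$ that occur.

\begin{lemma}\label{onetube}
Let the arcs $\tau_0,\tau_1$ be straight segments of bounded length in the unit
lattice. Then $A\#_{\tau_0}B$ and $A\#_{\tau_1}B$ are connected by $O(n^5)$ local
isotopies, through spheres of area $O(n)$ lying within bounded distance of $Q$.
\end{lemma}

\begin{proof}
\emph{Step 1. Crossing changes.} Suppose that an arc $\tau$ of length $O(n)$
undergoes a crossing change with itself. Up to a local isotopy, this replaces
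the later of the two strands by its band sum, along a short band, with a small
meridian circle of the earlier strand. Take a thin neighbourhood in $V$ of the
union of $A$ and the part of $\tau$ before that circle. Its frontier is a sphere
which meets $\tau$ only in the end face of the tube. Removing this face leaves a
disc which is disjoint from $\tau$ and bounded by the meridian.

Together with the band we get an embedded disc, made of $O(n)$ squares of a
finer lattice, which meets $\tau$ exactly in an arc of its boundary. By
shelling, we can move $\tau$ across this disc one square at a time. So the
crossing change is achieved by $O(n)$ local isotopies, through arcs of length
$O(n)$. This is the classical light bulb trick.

\smallskip
\emph{Step 2. Following a homotopy of walks.} Extend $\tau_1$, edge by edge,
along simple paths in $A$ and in $B$ until it has the same endpoints as
$\tau_0$. By Lemma~\ref{walks}, the two segments are then connected by a
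sequence of $O(n^4)$ walks from $A$ to $B$ whose weights are at most an absolute
constant $K$. Consecutive walks differ by an elementary homotopy, or by an
initial edge in $A$, or by a final edge in $B$.

For a vertex $x$ of $V$, let $U_x$ be the intersection of $V$ with the unit cube
centred at $x$. It is a ball. For an edge $xy$ of $V$ the set $U_x\cap U_y$ is a
disc, and so are the nonempty sets $U_x\cap A$ and $U_x\cap B$. Mark $K$ interior
points on each of these discs, by a rule depending only on its shape. There is
an absolute mesh $\eta_0$ such that any disjoint pairs of marked points on
$\partial U_x$ can be joined inside $U_x$ by disjoint paths of the lattice
$\eta_0\Z^3$. Hence each of our walks is followed by an arc in $\eta_0\Z^3$,
which runs through the corresponding balls $U_x$ in order and meets the discs
only in marked points. Its length is $O(n)$.

To pass to the next walk, we redraw the arc in the balls $U_x$ at the vertices
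of one edge or square. The union of these balls is contractible. So the old and
the new arc differ by a homotopy of bounded support, in which an endpoint may
move on $A$ or $B$. The same holds for $\tau_i$ and any arc following it. In
general position, such a homotopy consists of isotopies and crossing changes.

Only finitely many local situations occur. Therefore each redrawing takes a
bounded number of local isotopies and crossing changes, all in one fixed
lattice. Step~1 realizes the crossing changes in a fixed refinement of it. Let
$\eps_0$ be a quarter of the mesh of this refinement. This proves the lemma. We
shall apply it after scaling by $16$, so we set $\eps:=\eps_0/16$.
\end{proof}

\subsection{Trees of tubes}

Let $S$ be a nonempty system. We define a graph $\Gamma(S)$ whose vertices are
the unit cubes and the spheres of $S$. Two cubes are joined by an edge if they
share a face which is not in $S$. Each face of a cube that lies in $S$ gives an
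edge from the cube to the sphere containing that face.

Represent the cube $v+[0,1]^3$ by the point $v+\frac38(1,1,1)$ if it is black,
and by $v+\frac58(1,1,1)$ if it is white. Draw the edges as segments parallel to
the axes, ending at these points or on $S$. The two offsets keep apart the edges
which reach a square from opposite sides.

Let $T\subset\Gamma(S)$ be a finite forest containing all spheres of $S$. Take
the cubes of side $\frac18$ centred at the points representing vertices of $T$,
together with the prisms of the same cross-section along the edges of $T$.
Flipping their union turns $S$ into a $\frac1{16}$-surface $S_T$. It has one
component for each component of $T$. Each of these is a connected sum of
spheres, hence a sphere. We call $T$ a \emph{tubing} of $S$ if it is a tree.

\begin{lemma}\label{retube}
Let $|S|=O(n)$, and let $T,T'$ be tubings of $S$ with $O(n)$ edges. Then $S_T$
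and $S_{T'}$ are connected by $O(n^6)$ local isotopies, through spheres of area
$O(n)$ within bounded distance of the bounding box of $S_T\cup S_{T'}$.
\end{lemma}

\begin{proof}
Attaching a leaf to a tubing changes the sphere by a local isotopy. So we may
extend both trees to spanning trees of $T\cup T'$. Two spanning trees are
connected by $O(n)$ exchanges of one edge for another. In an exchange, the common
forest has two components and gives two disjoint spheres $A,B$. Each of the two
edges adds a short straight tube between them. Narrow these tubes by local
isotopies, scale by $16$, and apply Lemma~\ref{onetube} with $Cn$ in place of $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lift}]
A connected system has the tubing with a single vertex, for which $S_T=S$. By
Lemma~\ref{retube} it therefore suffices to treat one operation (i)--(iv),
leading from $S$ to $S'$, with tubings of our choice. These tubings must have
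$O(n)$ edges and stay within bounded distance of the bounding boxes.

\smallskip
\emph{Flipping a block $q$.} Take a smallest hull of $S$ near its bounding box.
Add the cubes touching $q$, and remove the cubes of $q$. The resulting set $X$ is
connected through faces, because the cubes surrounding a block are. Consider the
edges of $\Gamma(S)$ which arise from common faces of two cubes of $X$. They form
a connected graph. It contains every sphere of $S$, except $\partial q$ in the
case of a deletion. Let $T$ be a spanning tree of this graph. Its tubes are
disjoint from $q$.
\begin{itemize}
\item For a push, $T$ is a tubing of both systems. The spheres $S_T$ and $S'_T$
differ by pushing a disc across the ball $q$.
\item A cut splits one sphere in two, so $T$ becomes a forest with two components
in $\Gamma(S')$. Add the vertex $q$ and its two edges to the new spheres. This
gives a tubing $T'$ of $S'$, and $S'_{T'}$ arises from $S_T$ by narrowing the neck
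in $q$.
\item For a deletion, $T$ is a tubing of $S'$. One more edge, leading to
$\partial q$, gives a tubing of $S$. The corresponding sphere is $S'_T$ with a
small bulb attached.
\end{itemize}
In all three cases the two spheres differ by a local isotopy.

\smallskip
\emph{Duplicating the layer $k\le x_3\le k+1$.} Let $T$ be a tubing of $S$ that
uses only cubes of a smallest hull. Near the plane $x_3=k+\frac18$, the surface
$S_T$ is a vertical cylinder and $g_{S_T}$ does not depend on $x_3$. Cut along
this plane and insert a cylinder whose height grows from $0$ to $1$. The bounds
\eqref{regular} persist, so the thickness stays above $1/C$. We end at the
rounding of $S'_{T'}$, where the tubing $T'$ arises from $T$ by subdividing the
edges that cross the plane. The area remains $O(n)$.
\end{proof}

\section{Removing a sphere by moves}\label{sec:remove}

We now prove the combinatorial half of the main theorem.

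\begin{proposition}\label{remove}
A lattice sphere of area $N$ and diameter $d$ can be turned into the empty system
by $O(N^4)$ moves, through systems of size $O(N)$ and diameter $O(d)$.
\end{proposition}

\subsection{Flipping product regions}

\begin{lemma}\label{product}
Let $Z\cong D\times[0,1]$, where the disc $D$ is divided into cells $c$ such that
the sets $c\times[0,1]$ are blocks, at least one of them a unit cube. Suppose that
a system $S$ satisfies
\[
Z\cap S=(\alpha\times[0,1])\cup(D\times E),
\]
where $E\subset\{0,1\}$ and $\alpha$ is either $\partial D$ or a nondegenerate
arc in $\partial D$. Then the blocks of $Z$ can be flipped one at a time, each
flip being a move.
\end{lemma}

\begin{proof}
If $\alpha=\partial D$, shell $D$, keeping for last a cell whose block is a unit
cube. When any other cell $c$ is removed, its block meets the current surface in
$(\text{an arc}\times[0,1])\cup(c\times E)$. This is a disc, so the flip is a
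push. The last flip is a cut, a push or a deletion, according as $E$ has $0$, $1$
or $2$ elements.

If $\alpha$ is an arc, glue an auxiliary cell to $D$ along the complementary arc.
Shell the enlarged disc, keeping this cell for last. Then all blocks of $Z$ are
flipped by pushes.
\end{proof}

\subsection{Systems contained in a cube}

\begin{lemma}\label{cube}
Let $S=S'\cup S''$ be a system of size $n$. Suppose that $S''$ lies in a lattice
cube $Q$ of side $R$, and that $S'$ misses the $6R$-neighbourhood of $Q$. Then
$O(R^8)$ moves lead from $S$ to $S'$, through systems of size $O(n+R^3)$ and
diameter $O(\diam S+R)$.
\end{lemma}

\begin{proof}
Assume $S''\ne\emptyset$. Duplicate once every vertical layer that crosses $Q$.
This multiplies the size by at most $4$, and we undo it at the end. All other
moves will take place within distance $5R$ of the stretched cube, which gives the
bounds on size and diameter. Colours now refer to $S''$ alone.

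\smallskip
\emph{Step 1. Cross-sections.} Let $f_k$ be the colouring of the layer
$k\le x_3\le k+1$, viewed as a colouring of the unit squares of the plane. It is
constant on \emph{big squares} of side $2$. Call a planar colouring
\emph{regular} if it has no checkerboard around a vertex. The boundary between
its colours is then a union of disjoint circles.

We claim that one can pass from $f_k$ to $f_{k+1}$ through regular colourings, by
recolouring one at a time the squares where they differ. Group the unit squares
into quadruples around the vertices of the big squares, and treat the quadruples
in lexicographic order. There are three kinds of vertices to check.
\begin{itemize}
\item At the centre of a quadruple a checkerboard can be avoided. As long as two
or more of its squares remain to be recoloured, two different choices give
patterns differing in exactly two squares. These cannot both be checkerboards.
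\item At the centre of a big square the lexicographic order excludes a
checkerboard.
\item At the midpoint of a side of a big square, one of the two adjacent
quadruples is coloured entirely by $f_k$ or entirely by $f_{k+1}$. A checkerboard
there would give one around a horizontal edge of $S''$ at height $k+1$, which is
impossible.
\end{itemize}

\emph{Step 2. Cups.} Let $\gamma$ be the union of the circles of a regular
colouring, and let $\Delta(c)$ be the disc bounded by a circle $c$. At most $R$
circles can be nested. A \emph{depth function} assigns an integer
$1\le t(c)\le2R+3$ to each circle, with $t(c)<t(c')$ whenever $c$ lies inside
$c'$. The \emph{cups}
\[
\bigl(c\times[k-t(c),k]\bigr)\cup\bigl(\Delta(c)\times\{k-t(c)\}\bigr)
\]
are then disjoint discs. Each consists of a wall and a floor. Any two depth
functions are connected by unit changes through depth functions: go up to their
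maximum, treating outer circles first. Each unit change is realized by
Lemma~\ref{product}. So we can pass between any two depth functions by $O(R^5)$
moves.

We sweep upwards through surfaces of the following form. Above height $k+1$ the
colouring is the original one. The layer $[k,k+1]$ carries one of the colourings
$g$ between $f_k$ and $f_{k+1}$ from Step~1. Below height $k$ the circles of $g$
are closed by cups. We start below $Q$ with $g$ all white, which gives $S''$.
When $g$ reaches $f_{k+1}$, we increase $k$ by one. Above $Q$ nothing is left. It
remains to carry out each of the $O(R^3)$ recolourings of one square.

\smallskip
\emph{Step 3. Recolouring a square $s$.} Let $\gamma$ and $\gamma'$ be the unions
of circles before and after the change. Both colourings are regular. Hence
$\gamma\cap\partial s$ is empty, an arc, two opposite sides, or all of
$\partial s$. Call a circle of $\gamma$ or $\gamma'$ \emph{special} if it meets
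$s$. The other circles are common to $\gamma$ and $\gamma'$.

Put $a=R+1$. Give the nonspecial circles which do not enclose $s$ depths at most
$R$. Give those which enclose $s$ depths between $a+2$ and $2R+2$. None of their
cups will meet the regions flipped below.

\emph{Case 1: neither $\gamma$ nor $\gamma'$ has two nested special circles.}
Give all special circles depth $a$. Flip the cubes of the column
$s\times[k-a,k+1]$ from the top down. Each cube but the last meets the current
surface in its top face and in the side faces over $\gamma\cap\partial s$. This
is a disc, so the flip is a push. The same holds for the last cube, unless $s$
lies inside a special circle of $\gamma$. In that event the bottom face belongs
to the surface too, and the flip is a push, a cut or a deletion, according as
$\gamma\cap\partial s$ is an arc, two sides or $\partial s$. We obtain the cups
of $\gamma'$.

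In the remaining cases one of $\gamma,\gamma'$ has special circles $c_1$ and
$c_2$, with $c_2$ inside $c_1$. The other has a single special circle $c_0$, and
$\Delta(c_1)=\Delta(c_0)\cup s\cup\Delta(c_2)$. Put $t(c_2)=a$ and
$t(c_0)=t(c_1)=a+1$, and let
\[
Z=\Delta(c_2)\times[k-a-1,k-a].
\]
Flip first the column $s\times[k-a-1,k+1]$, from the top down, and then $Z$.

\emph{Case 2: $c_1$ and $c_2$ belong to $\gamma$.} The flips in the column are
pushes, since the last cube meets the surface in its top, its bottom and one
side. Afterwards $Z$ meets the surface in its top, its bottom and one lateral
square. So Lemma~\ref{product} applies.

\emph{Case 3: $c_0$ belongs to $\gamma$.} Every cube of the column meets the
surface in its top and two opposite sides, so again all flips are pushes.
Afterwards $Z$ meets the surface exactly in its lateral boundary, and
Lemma~\ref{product} applies.

In both cases the result consists of the cups of $\gamma'$.
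\end{proof}

\subsection{Normalization on a coarse grid}

\begin{proof}[Proof of Proposition~\ref{remove}]
Put $\rho=\lceil N^{1/3}\rceil$. Then $2\le\rho\le Cd$.

\smallskip
\emph{Step 1. Stretching.} In each of the three directions, mark the layers whose
index lies in one residue class modulo $\rho$. Every square of the sphere crosses
exactly two layers, and they have different directions. Let $L$ be the number of
crossings of squares with marked layers. Call a square \emph{marked} if it
crosses two marked layers, and let $M$ be the number of marked squares. For random
residue classes the mean of $L$ is $2N/\rho$ and that of $M$ is $N/\rho^2$. So we
can arrange that
\begin{equation}\label{LM}
L\le 6N/\rho,\qquad M\le 3N/\rho^2\le3\rho .
\end{equation}
By duplications, replace every marked layer with $500\rho$ copies of itself.
Layers away from the sphere only translate it, so this takes $O(N)$ moves. All
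spheres obtained on the way have area at most $N+500\rho L+(500\rho)^2M=O(N)$.

Each axis is now divided into \emph{short} intervals of length $\rho-1$,
alternating with \emph{long} intervals of length $500\rho$. The colouring does not
depend on a coordinate as long as that coordinate stays in one long interval. The
\emph{core} of a long interval is what remains after removing $7\rho$ at each end.
We write $Y^r$ for the closed $r$-neighbourhood of an interval, square or cube $Y$.

\smallskip
\emph{Step 2. The faces of the grid.} Take a long interval $I$ on one axis and
short intervals $J_1,J_2$ on the other two. Put $F=(J_1\times J_2)^1$, a square of
side $\rho+1$. The cross-section of the surface is the same at all levels in $I$.
Inside $F$ it consists of circles and of arcs ending on $\partial F$. In
$F^{2\rho}\setminus F$ it consists of the straight continuations of these arcs.
Summed over all choices of $I$ and $F$, the curves in $F$ have length at most
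$2L$. Each marked square accounts for four endpoints, so there are $2M$ arcs in
total.

Fix a corner square of $F$. For each curve $c$ in $F$, let $\Delta(c)$ be the disc
which $c$ cuts off from $F$ and which does not contain that square. These discs
are nested or disjoint. Let $\nu(c)$ be the number of them that contain
$\Delta(c)$. Every square of $F$ is at most $2\rho$ steps from the corner, so
$1\le\nu(c)\le2\rho$. Let $D(c)$ be the set of points of $F^{\nu(c)}$ whose nearest
point in $F$ lies in $\Delta(c)$. For a circle, $D(c)=\Delta(c)$. For an arc,
$D(c)$ is a disc bounded by $c$, its two continuations, and an arc
$c^*\subset\partial F^{\nu(c)}$. Let $I(c)$ be $I$ with $7\rho-\nu(c)$ removed at
each end.

Flip the regions $D(c)\times I(c)$ in order of decreasing $\nu(c)$. When the turn
of $c$ comes, the curves inside $\Delta(c)$ have been treated over strictly longer
intervals. The circles among them have disappeared there, and the arcs have been
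moved beyond $F^{\nu(c)}$. So $D(c)\times I(c)$ meets the surface exactly in the
cylinder over $c$ and its continuations. We can therefore flip it layer by layer,
by Lemma~\ref{product}.

Do this for all $I$ and $F$, in all three directions. The regions belonging to
different choices are disjoint. Indeed, $F^{2\rho}$ reaches at most $3\rho$ into
the long intervals, while $I(c)$ stays at least $5\rho$ away from their ends.

The new colouring still does not depend on a coordinate while that coordinate
stays in a core. The cross-sections over the cores now consist only of the arcs
$c^*$ and of straight segments coming from marked squares.

\smallskip
\emph{Step 3. The cubes of the grid.} For short intervals $J_1,J_2,J_3$ on the
three axes put $Q=(J_1\times J_2\times J_3)^{8\rho}$. The faces of $Q$ lie in the
cores. Hence every unit cube of $Q^{204\rho}\setminus Q$ has the colour of the
nearest unit cube of $Q$. In other words, the surface is a product in this collar.
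The cubes $Q^{204\rho}$ are pairwise disjoint.

The surface meets $\partial Q$ in disjoint circles. By Step~2, each of them crosses
an edge of $Q$, at a point which comes from a marked square. A marked square gives
one such point on each of four cubes $Q$. So there are at most $M\le3\rho$ circles
on each $\partial Q$, and at most $4M$ altogether.

Fix a corner of $Q$. For a circle $c$ on $\partial Q$, let $\Delta(c)$ be the disc
bounded by $c$ which misses that corner, and define $1\le\nu(c)\le3\rho$ as before.
In order of decreasing $\nu(c)$, flip the part of the collar that lies over
$\Delta(c)$ between
\[
\partial Q^{4\rho-\nu(c)}\qquad\text{and}\qquad\partial Q^{200\rho+\nu(c)} .
\]
At its turn, this region meets the surface exactly in its lateral boundary. We flip
it shell by shell, using Lemma~\ref{product}. To do so, group the unit cubes of
$Q^{j+1}\setminus Q^j$ according to the nearest unit cube of $Q^j$. The groups are
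blocks of $1$, $3$ or $7$ cubes and give the required product structure. Since
$j\ge1$, there is a block consisting of one cube over each $\Delta(c)$.

After these flips, part of the system lies in the cube $Q^{4\rho}$, of side at most
$25\rho$. The rest misses $Q^{200\rho}$. Remove the first part by Lemma~\ref{cube}.
Repeat this for each of the $O(N)$ cubes $Q$ that meet the surface. Steps~2 and~3
take $O(N\rho^8)=O(N^4)$ moves.

\smallskip
\emph{Step 4. The size so far.} Let $X$ be the union of the stretched sphere from
Step~1, the boundaries of all regions $D(c)\times I(c)$, and the boundaries of the
regions flipped in the collars. Each new piece touches the earlier ones, so $X$ is
connected.

A circle $c$ in Step~2 contributes area $O(\rho\cdot\operatorname{length}c)$. An
arc contributes the same amount plus $O(\rho^2)$. A circle in Step~3 adds two discs
of area $O(\rho^2)$. By \eqref{LM},
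\[
|X|=O(N+\rho L+\rho^2M)=O(N).
\]
Outside the applications of Lemma~\ref{cube}, each system in Steps~2 and~3 lies in
the union of $X$ and one box of side $O(\rho)$ which meets $X$. Its size is
therefore $O(N+\rho^3)=O(N)$, and its diameter is $O(d+\rho)=O(d)$. During those
applications the same bounds hold by Lemma~\ref{cube}.

\smallskip
\emph{Step 5. Shrinking.} The remaining system lies outside all cubes $Q$. Each of
its squares lies either in a cylinder over a cross-section from Step~2, or in one of
the outer discs created in Step~3. A marked square gives one coordinate plane, an
arc $c^*$ at most four, and an outer disc at most six. So the whole system is
contained in at most
\[
M+4\cdot2M+6\cdot4M=33M\le99\rho
\]
planes parallel to the coordinate planes.

If a lattice plane contains no square of the system, then the two adjacent layers
are coloured alike, and we can undo a duplication. This increases neither size nor
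diameter. After $O(N)$ such moves the system lies in a cube of side $99\rho$. A last
application of Lemma~\ref{cube} removes it.
\end{proof}

\section{From lattice spheres to energy bounds}\label{sec:end}

\subsection{Thick spheres}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Lemma~\ref{approx} to $10^4\,\Sigma$. We get a lattice sphere of area
$N\le C|\Sigma|$ and diameter at most $C\diam\Sigma$. Follow the moves of
Proposition~\ref{remove}, and stop just before the system first becomes empty. At
that moment it is the boundary of a unit cube. Proposition~\ref{lift} turns these
$O(N^4)$ moves into an isotopy which takes time $O(N^{10})$. One fixed isotopy then
leads from the rounded unit cube to a round sphere.

All spheres on the way have area $O(|\Sigma|)$, diameter $O(\diam\Sigma)$, and
thickness at least an absolute constant $\delta\in(0,1)$. Dilate the whole isotopy
by $1/\delta$, so that it consists of thick spheres. Join its two ends by homotheties
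to $\Sigma$ and to a round sphere of radius $1$. The homotheties take time
$O(\diam\Sigma)$, which is $O(|\Sigma|)$ for a thick sphere.
\end{proof}

\subsection{Finite exponents}

In this subsection constants may depend on $p$. We use both directions of the main
theorem of \cite{KSM}, in the quantitative form given by its proof. Let $\Sigma$ be a
closed embedded $W^{2,p}$ surface in $\R^3$.
\begin{enumerate}
\item[(a)] There is $c=c(p)>0$ such that, if $\int_\Sigma\K^p\le c$, then in each
ball $B(x,10)$ with $x\in\Sigma$ the surface is a graph over its tangent plane at
$x$. The graph function satisfies $|Df|\le\frac1{100}$ and $\|D^2f\|_{L^p}\le1$ on
the disc of radius $10$ \cite[Sections 3.2--3.4]{KSM}.
\item[(b)] Suppose that each set $\Sigma\cap B(x,r)$ with $x\in\Sigma$ lies in the
graph of a function on a disc of radius $2r$ centred at $x$, of $W^{2,p}$ norm at
most $\Lambda$. Then $\int_\Sigma\K^p\le C(p,r,\Lambda)|\Sigma|$. This follows from
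the pointwise bound for $\K$ by a maximal function of $D^2f$ in
\cite[Section 4]{KSM}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{finitep}]
Scale $\Sigma$ so that $\int_\Sigma\K^p=c$. Then
$|\Sigma|=C\,\E_p(\Sigma)^{p/(p-2)}$, so it suffices to find an isotopy with
$\E_p\le C|\Sigma|$.

Choose a maximal $1$-separated set $\{x_j\}\subset\Sigma$. Let $\{\psi_j\}$ be a
smooth partition of unity on $\{\dist(\cdot,\Sigma)<1\}$, subordinate to the balls
$B(x_j,3)$ and with bounded derivatives. Let $f_j$ be the graph function at $x_j$
from (a). In the corresponding coordinates, with the third axis along the outer
normal, put $u_j(y)=y_3-f_j(\pi_jy)$, where $\pi_jy=(y_1,y_2)$. Set
$u=\sum_j\psi_ju_j$.

The function $u$ vanishes on $\Sigma$ and has opposite signs on its two sides, with
$|u|\ge\frac12\dist(\cdot,\Sigma)$. On $\Sigma$ its gradient is within $\frac1{10}$
of the unit normal. By Morrey's inequality, $\nabla u$ is uniformly H\"older
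continuous. Moreover,
\begin{equation}\label{hessian}
|D^2u(y)|\le C\Bigl(1+\sum_{j:\,|y-x_j|<3}|D^2f_j|(\pi_jy)\Bigr).
\end{equation}

Let $v$ be a mollification of $u$ at a sufficiently small scale, depending only on
$p$. Then $v$ is $C^1$-close to $u$ and has bounded second derivatives. The zero sets
$\Sigma_t$ of $(1-t)u+tv$ in $\{\dist(\cdot,\Sigma)<\frac12\}$ form a $C^1$ isotopy
with $|\Sigma_t|\le C|\Sigma|$. Near $x_j$ they are Lipschitz graphs over the range of
$\pi_j$, with a uniform constant. Hence the right-hand side of \eqref{hessian} has
bounded $L^p$ norm on each unit piece of $\Sigma_t$. Implicit differentiation,
justified by smooth approximation of the $f_j$, now bounds the local graph functions
of $\Sigma_t$ in $W^{2,p}$. By (b) we get $\E_p(\Sigma_t)\le C|\Sigma|$ for
$0\le t\le1$.

By \eqref{level}, the sphere $\Sigma_1=\{v=0\}$ has thickness at least $1/C$. So
$\E_\infty(\Sigma_1)\le C|\Sigma|$. Theorem~\ref{main} joins it to a round sphere
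through spheres with $\E_p\le\E_\infty\le C|\Sigma|$.
\end{proof}

\end{document}
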